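\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Rigidity of nearly K\"ahler sine-cones]{Rigidity of nearly K\"ahler sine-cones and obstructions to removing their conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nearly K\"ahler sine-cone over any compact non-round Sasaki-Einstein $5$-manifold $N$ is rigid: a nearby nearly K\"ahler structure which keeps one of the two conical singularities, the other being either kept or replaced by a smooth Calabi-Yau bubble, is again a sine-cone. If $1$ and $4$ are not eigenvalues of the Laplacian on coclosed $2$-forms of $N$, the singularities cannot both be replaced by smooth bubbles either. This covers all regular and all toric $N$. For the homogeneous $S^2\times S^3$ no hypothesis on the convergence is needed: its sine-cone is not a Gromov-Hausdorff limit of smooth nearly K\"ahler manifolds. In fact, for some $\varepsilon_0>0$, the nearly K\"ahler $6$-manifolds of volume at least $(\frac{16}{27}-\varepsilon_0)\Vol(S^6)$ form a compact set.
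\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N$ be a compact Sasaki-Einstein $5$-manifold, given by an $SU(2)$-structure $(\eta,\omega_i)$ with
\[
d\eta=-2\omega_3,\qquad d\omega_1=3\eta\wedge\omega_2,\qquad d\omega_2=-3\eta\wedge\omega_1 .
\]
An $SU(3)$-structure $(F,\Psi_+,\Psi_-)$ is \emph{nearly K\"ahler} if $dF=3\Psi_+$ and $d\Psi_-=-2F\wedge F$; its metric then has $\mathrm{Ric}=5g$. Fern\'andez, Ivanov, Mu\~noz and Ugarte \cite[Theorem 3.7]{FIMU} proved that
\begin{equation}\label{sine}
F=\sin^2t\,(\sin t\,\omega_1+\cos t\,\omega_3)+\sin t\,\eta\wedge dt,\qquad g_S=dt^2+\sin^2t\,g_N
\end{equation}
determine such a structure on the sine-cone $S$ of $N$. Unless $N$ is the round sphere, $S$ has conical singularities at $t=0$ and $t=\pi$.

We strengthen this theorem in two ways. We show that \eqref{sine} gives all the nearby structures with such singularities, and that for a large class of $N$ the singularities cannot be removed.

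Removing them by gluing in asymptotically conical Calabi-Yau manifolds is the idea that guided Foscolo and Haskins \cite{FH} to their examples on $S^6$ and $S^3\times S^3$. For the homogeneous $N=S^2\times S^3$ they found incomplete solutions which smooth one vertex and converge to $S$. So any obstruction must be global. It must also use more than the Einstein equation, because some Einstein sine-cones are limits of smooth Einstein manifolds \cite{Bo}.

The closest earlier result is due to Schiemanowski \cite{Sch}. For arbitrary nearly K\"ahler conifolds he excludes desingularizations which depend smoothly on the gluing parameter and whose bubble decays at a rate less than $-3$. He conjectures a Gromov-Hausdorff version under the same condition on rates. The two bubbles for $S^2\times S^3$ have rates $-2$ and $-3$, so they lie outside both his theorem and his conjecture. Kr\"oncke \cite{Kr} studied infinitesimal Einstein deformations of sine-cones. In dimension four, spherical orbifolds with isolated singularities are isolated among Einstein orbifolds \cite{Oz,HO}. The infinite families of nearly K\"ahler manifolds recently obtained by Zhou \cite{Zh} collapse, so they do not approach a sine-cone.

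In Section \ref{s2} we define \emph{simple degenerations} to $S$. These are sequences in which each vertex either stays conical or is replaced by one smooth bubble. No symmetry, rate of decay or smooth dependence on a parameter is assumed.

In Section \ref{s3} we prove, for every non-round $N$, that a simple degeneration with at least one conical vertex consists eventually of sine-cones (Theorem \ref{A}). The tool is a $2$-form built from the Hessian of the first eigenfunction. Hessians of potentials on the bubble were used in \cite{BH,Sch}, and the exactness of the square of its K\"ahler form is taken from \cite{Sch}.

In Sections \ref{s4} and \ref{s5} we show that there is no simple degeneration with two bubbles if $N$ is \emph{non-resonant}, that is, if $1$ and $4$ are not eigenvalues of the Laplacian on coclosed $2$-forms of $N$ (Theorem \ref{B}). When $b_2(N)>0$ the linearized problem does have solutions. They are given by Legendre functions, as in the invariant case \cite{FH}, and we rule them out by a logarithmic and a cubic obstruction. A higher order obstruction of the same flavour occurs for the cylinder over the Simons cone \cite{Sz}.

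Finally, in Section \ref{s6} we show that regular and toric manifolds, among them the $Y^{p,q}$, are non-resonant. We then prove that the sine-cone over the homogeneous $S^2\times S^3$ is not a Gromov-Hausdorff limit of smooth nearly K\"ahler manifolds, and that compactness persists below its volume $\frac{16}{27}\Vol(S^6)$ (Theorem \ref{C}). We do not prove this unrestricted statement for other $N$; see the Question at the end.

\section{Simple degenerations to a sine-cone}\label{s2}

Throughout, $N$ is compact, connected, Sasaki-Einstein and not the round sphere. Its cone is $C$, with radius $r$, and $\Delta=d\delta+\delta d$. By the Lichnerowicz-Obata theorem $\lambda_1(N)>5$, so $C$ has no non-zero parallel vector field. The letter $\xi$ denotes harmonic $2$-forms on $N$, which we identify with their classes and their pull-backs. At a conical singularity the metric is required to approach a cone with smooth link at a polynomial rate, with all derivatives.

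\begin{defn}\label{def}
A sequence $(M_i,g_i)$ of compact nearly K\"ahler $6$-manifolds, possibly with conical singularities, is a \emph{simple degeneration} to $S$ if there are numbers $0\le\tau_i^\pm\to0$ and embeddings $\Phi_i:(\tau_i^+,\pi-\tau_i^-)\times N\to M_i$, whose images have two complementary components, such that:
\begin{itemize}
\item[i)] For every $k$,
\[
\lim_{R\to\infty}\limsup_{i\to\infty}\ \sup_{R\tau_i^+<t<\pi-R\tau_i^-}\sin^kt\,|\nabla^k(\Phi_i^*g_i-g_S)|=0 .
\]
\item[ii)] At each end, either $\tau_i^\pm=0$ for all $i$ and the component is a conical singular point, or $\tau_i^\pm>0$ and the following holds. The metrics $(\tau_i^\pm)^{-2}g_i$, based at that component, converge smoothly to a smooth complete manifold $Y_\pm$, the \emph{bubble}, and the rescaled $\Phi_i$ converge to a chart on the complement of a compact subset of $Y_\pm$.
\end{itemize}
\end{defn}

We drop the index $i$, pass freely to subsequences, and write $\lesssim$ for inequalities with constants independent of $i$. The equator $t=\pi/2$ divides $M$ into halves $U_+$ and $U_-$. The rescaled $SU(3)$-structures converge to a Calabi-Yau structure on each bubble, with K\"ahler form $\omega$. A bubble is asymptotic to $C$, so it is not flat and has no non-zero parallel vector field.

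Let $\rho$ be a weight comparable to $\sin t$ on the image of $\Phi$ and to $\tau^\pm$ on the two components. On a bubble, $\rho$ denotes its rescaled limit. Put $[\zeta]_b=\sup\rho^b|\zeta|$. A sequence of points lies, up to a subsequence, in the \emph{bulk} ($\rho\gtrsim1$), in a \emph{neck} ($\tau^\pm\ll\rho\ll1$) or in a \emph{bubble} ($\rho\lesssim\tau^\pm$). Rescaling by $\rho$ at these points gives the limit $S$, $C$ or $Y_\pm$, respectively.

Interior estimates at the scale $\rho$ give
\begin{equation}\label{int}
[d\zeta]_{b+1}\lesssim[\zeta]_b+[\delta d\zeta]_{b+2}+[\delta\zeta]_{b+1},
\end{equation}
together with local H\"older bounds for $\zeta$ and $d\zeta$. If $M$ is smooth, the Green functions of $\Delta$ and $\Delta+5$ on functions are $\lesssim d(x,y)^{-4}$ by the Li-Yau estimates. The same holds for $\Delta$ on a bubble. We use this together with
\begin{equation}\label{green}
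\int d(x,y)^{-4}\rho(y)^{-b}\,dy\lesssim\rho(x)^{2-b},\qquad 2<b<6 .
\end{equation}

Call $b$ \emph{generic} if no non-zero harmonic $2$-form or $3$-form on $C\setminus\{0\}$ is bounded by $r^{-b}$. By separation of variables, this fails only for a discrete set of $b$. We fix
\[
a=2+\epsilon,\qquad 0<\epsilon<\tfrac1{100},
\]
such that $a$ and $a+1$ are generic and $\epsilon^2$ is smaller than every positive eigenvalue of $\Delta$ on forms of $N$.

For a $2$-form $\beta$ and a $3$-form $\sigma$ on a $6$-manifold, computing the Hodge star of the metric cone, with radius $s$, shows that
\begin{equation}\label{cone}
s^k ds\wedge\beta+s^{k+1}\sigma\ \text{ is coclosed}\iff \delta\beta=0,\ \ \delta\sigma=(k+2)\beta .
\end{equation}
In particular $s^l\zeta$ is harmonic if the $2$-form $\zeta$ satisfies $\delta\zeta=0$ and $\delta d\zeta=l(l+1)\zeta$.

\begin{lem}\label{sinelem}
Let $\zeta\neq0$ be a coclosed $2$-form on $(0,\pi)\times N\subset S$ with $\delta d\zeta=\mu\zeta$ and $|\zeta|\lesssim\sin^{-a}t$.
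\begin{itemize}
\item[i)] If $\mu=6$, then
\[
\zeta=P_2(\cos t)\,\xi+Q_2(\cos t)\,\xi'+\sin t\cos t\,\theta_1+\sin^2t\,\theta_2 .
\]
Here $P_2,Q_2$ are the Legendre functions, and $\theta_j$ is a coclosed $2$-form on $N$ with $\Delta\theta_j=j^2\theta_j$. If $d\zeta\in L^2$, then $\xi'=0$.
\item[ii)] If $0\le\mu\le\epsilon$ and $d\zeta\in L^2$, then $\mu=0$ and $\zeta=\xi$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\mu=l(l+1)$ with $0\le l\le2$. The cone over $S$ is $\RR\times C$. Contracting $s^l\zeta$ with the parallel field $\nabla(s\cos t)$ gives a harmonic $1$-form $\Theta$, whose norm is homogeneous of degree $l-2$ and is $\lesssim\sin^{1-a}t$ at $s=1$. Integrate the Bochner formula over $s=1$. The boundary terms at the vertices vanish, and we get
\[
(2l-4)(2l+1)\int|\Theta|^2=2\int|\nabla\Theta|^2 .
\]
So $\Theta$ is parallel. It annihilates $s\partial_s$, whose covariant derivative is the identity, and hence $\Theta=0$.

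Thus $\partial_t\lrcorner\zeta=0$, and $\zeta$ is a curve of coclosed forms on $N$. Its coefficient $A(t)$ along an eigenform of eigenvalue $\kappa$ satisfies
\[
-\frac{(\sin t\,A')'}{\sin t}+\frac{\kappa A}{\sin^2t}=l(l+1)A,\qquad |A|\lesssim\sin^{-\epsilon}t .
\]
If $\kappa>0$, then $\sqrt\kappa>\epsilon$, so $A$ is regular at both ends. For $A\ne0$ this forces $l-\sqrt\kappa$ to be a non-negative integer. If $\kappa=0$, a logarithmic singularity has infinite energy $\int A'^2\sin t\,dt$, and the only solutions without one are the Legendre polynomials. Both assertions follow.
\end{proof}

\begin{lem}\label{bub}
Let $Y$ be a bubble.
\begin{itemize}
\item[i)] $Y$ is $1$-convex, contains no compact divisor, and $H^2_c(Y,\RR)=0$.
\item[ii)] A coclosed $2$-form $B$ with $\delta dB=0$ and $|B|\lesssim\rho^{-a}$ vanishes.
\item[iii)] An exact coclosed $3$-form $\gamma$ with $|\gamma|\lesssim\rho^{-a-1}$ vanishes.
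\end{itemize}
\end{lem}

\begin{proof}
i) The function $r^2$ is strictly plurisubharmonic near infinity. Since $F^2$ is exact, so is $\omega^2$, and this excludes compact divisors. Hence the Remmert reduction of $Y$ contracts only curves. A three-dimensional Stein space has $H_4=0$ \cite{Na}, so $H_c^2(Y)\cong H_4(Y)=0$.

ii) Integration by parts gives $dB=0$, the boundary term being $O(r^{-2\epsilon})$. Radial integration from infinity gives a primitive of size $O(r^{-1-\epsilon})$ on the end. By i) there is a global primitive $\vartheta$ with this decay. Using \eqref{green}, solve $\Delta v=\delta\vartheta$ with $v=O(\rho^{-\epsilon})$. Then $\vartheta-dv$ is a harmonic $1$-form tending to zero, so it vanishes by the Bochner formula. Thus $B=0$.

iii) Radial integration gives a primitive of size $O(r^{-a})$ on the end. Any global primitive differs from it there by a closed $2$-form, which is cohomologous to a pull-back from $N$. So $\gamma=dB$ with $B=O(\rho^{-2})$, and $\int|\gamma|^2=0$ by Stokes' theorem.
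\end{proof}

\begin{lem}\label{cpt}
Let $\zeta_i$ be $2$-forms on $M_i$ with $[\zeta_i]_a=1$, let $\mu_i\to\mu$, and assume that
$[\delta d\zeta_i-\mu_i\zeta_i]_{a+2}+[\delta\zeta_i]_{a+1}\to0$.
Then a subsequence converges, locally uniformly and in $L^2$, to a non-zero coclosed form $\zeta$ on $S$ with $\delta d\zeta=\mu\zeta$ and $|\zeta|\lesssim\sin^{-a}t$.
\end{lem}

\begin{proof}
Rescale at points where $\rho^a|\zeta_i|\ge\frac12$. By \eqref{int} there is a non-zero limit. A limit on a neck is excluded because $a$ is generic, and a limit on a bubble by Lemma \ref{bub} ii). So the points lie in the bulk. The convergence holds in $L^2$ because $2a<6$.
\end{proof}

\section{The first eigenfunction}\label{s3}

Let $\Delta f=\lambda f$, where $\lambda$ is the first positive eigenvalue of $M$ (for the Friedrichs extension if $M$ is singular). The link of a singular point is close to $N$, and $\lambda_1(N)>5$. Hence the usual expansion at such a point gives $f=\mathrm{const}+O(r^{1+c})$, with derivatives, for some $c>0$ independent of $i$. This justifies the integrations by parts below.

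Put $h=\nabla^2f+\frac\lambda6fg$ and $P=|df|^2+\frac\lambda6f^2$, and normalize $f$ so that $P$ has mean $1$. The Bochner formula reads
\begin{equation}\label{boch}
-\tfrac12\Delta P=|h|^2-\tfrac56(\lambda-6)|df|^2 .
\end{equation}
Thus $\lambda\ge6$, and $\lambda-6$ is comparable to $\int|h|^2$. Testing with cut-offs of $\cos t$ shows that $\lambda\to6$.

Define $\alpha\ge1$ by $\alpha(\alpha+5)=\lambda$, and put $\mu=(\alpha+1)(\alpha+2)$, so that $\mu\to6$. The function $\hat f=s^\alpha f$ is harmonic on the cone over $M$. Let $\hh$ be its Hessian, evaluated at $s=1$. Then $h$ is the trace-free part of the restriction of $\hh$ to $M$, and $\hh=h+O(\alpha-1)$ where $f$ and $df$ are bounded. We write $A\cdot\zeta$ for the action of an endomorphism on forms as a derivation.

\begin{lem}\label{beta}
The forms
\begin{equation}\label{defbeta}
\beta=\alpha(\alpha+1)fF+(\alpha+1)\nabla f\lrcorner\Psi_++d(\nabla f\lrcorner F),\qquad \sigma=\frac{d\beta}{\alpha+1}
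\end{equation}
satisfy $\delta\beta=0$ and $\delta d\beta=\mu\beta$. The norm $|\hh|$ is comparable to $|\beta|+|\sigma|$. Where $f$ and $df$ are bounded, $\beta=h\cdot F+O(\alpha-1)$ and $\sigma=h\cdot\Psi_++O(\alpha-1)$.
\end{lem}

\begin{proof}
The form $\varphi=s^2ds\wedge F+s^3\Psi_+$ is parallel on the cone. So
\[
\hh\cdot\varphi=L_{\nabla\hat f}\varphi=d(\nabla\hat f\lrcorner\varphi)=s^\alpha ds\wedge\beta+s^{\alpha+1}\sigma .
\]
As $\hh$ is symmetric and trace-free, $*(\hh\cdot\varphi)=-\hh\cdot{*\varphi}=-L_{\nabla\hat f}{*\varphi}$ is closed. Now apply \eqref{cone}. The remaining assertions hold because $A\mapsto A\cdot\varphi$ is injective on symmetric tensors.
\end{proof}

\begin{pro}\label{one}
Let $b>0$ be generic. Assume that $b<1$, or that $b<2$ and $N$ is non-resonant. Let $v$ be $\rho^b(|\beta|+|\sigma|)$ on $U_+$ and $\rho^a|\beta|$ on $U_-$, and suppose that $0<\sup v<\infty$ for all $i$. Then $\tau^+>0$, and every sequence of points with $v\ge\frac12\sup v$ lies in the bubble $Y_+$.
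\end{pro}

\begin{proof}
Divide $f$ by $\sup v$ and rescale at these points, obtaining a non-zero limit. The neck and the bubble of $U_-$ are excluded as in Lemma \ref{cpt}. On the neck of $U_+$, both $\beta$ and $\sigma$ converge to harmonic forms bounded by $r^{-b}$, and these vanish.

A limit $\zeta$ in the bulk is given by Lemma \ref{sinelem} i), and satisfies $|\zeta|+|d\zeta|\lesssim t^{-b}$ as $t\to0$. The terms in $\xi,\xi'$ have size at least $t^{-2}$. The term in $\theta_1$ and the differential of the term in $\theta_2$ have size $t^{-1}$. Both are absent when $N$ is non-resonant. So $\zeta=0$ under either hypothesis.
\end{proof}

\begin{thm}\label{A}
Let $M_i$ be a simple degeneration to the sine-cone over a non-round Sasaki-Einstein manifold $N$, with a conical singularity at one end at least. Then for large $i$, $M_i$ is the nearly K\"ahler sine-cone \eqref{sine} over a Sasaki-Einstein manifold. In particular there is no bubble at the other end.
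\end{thm}

\begin{proof}
Say $\tau^+=0$, and take a generic $b\in(1-c,1)$. Then $\sup v<\infty$, so Proposition \ref{one} gives $\beta=0$ for large $i$. Hence $\hh=0$, which means that $\alpha=1$, $\nabla^2f=-fg$ and $|df|^2+f^2=1$.

The singular points have $f^2=1$. So $\{f=0\}$ is a smooth compact totally geodesic hypersurface, and $M$ is its metric sine-cone. This hypersurface is Sasaki-Einstein by \cite[Lemma 2.1]{FIMU}. The parallel form $\varphi$ is determined by its values along it, so the structure of $M$ is \eqref{sine}. The two vertices have the same link, so both are singular.
\end{proof}

\emph{From now until the end of Section \ref{s5}, $N$ is non-resonant and both ends are bubbles.} Then $f$ and $df$ are uniformly bounded, by Moser iteration and the gradient estimate. Any limit of $f$ satisfies $\nabla^2f=-fg$ on $S$, so it defines a parallel field on $\RR\times C$. After a choice of sign, $f\to\cos t$ uniformly. Put
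\[
\tau=\min(\tau^+,\tau^-),\qquad m=[\beta]_a,\qquad H=[\hh]_2 .
\]
Here $m>0$, since otherwise $M$ would be a sine-cone, as above.

Interior estimates give $|\hh|\lesssim\rho^{-1}$ and $|\hh|\lesssim m\rho^{-a-1}$. Proposition \ref{one} with $b\in(\frac32,2)$, applied at each end, gives $m\lesssim\tau^{1/2}$. Therefore
\begin{equation}\label{crude}
H\lesssim\sup\min(\rho,m\rho^{1-a})\lesssim m^{1/a}\lesssim\tau^{1/5}.
\end{equation}
From \eqref{boch} and \eqref{green} we also get
\begin{equation}\label{P}
\lambda-6\lesssim H^2,\qquad |P-1|\lesssim H^2\rho^{-2}.
\end{equation}

\section{Small eigenvalues and the logarithmic obstruction}\label{s4}

Let $W_\pm\subset H^2(N,\RR)$ be the image of $H^2(Y_\pm,\RR)$. By Lemma \ref{bub} i), the restriction $H^2(Y_\pm)\to W_\pm$ is injective. Since $H^1(N)=0$, the Mayer-Vietoris sequence gives $H^2(M)\cong W_+\cap W_-$.

Eigenforms of degree two with eigenvalue less than $5$ are coclosed, because $\Delta\ge5$ on $1$-forms. We call an $L^2$-unit eigenform of degree two \emph{low} if its eigenvalue $\nu$ is at most $\epsilon$.

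\begin{lem}\label{low}
\begin{itemize}
\item[i)] Harmonic $2$-forms on $M$ satisfy $[\psi]_2\lesssim\|\psi\|_{L^2}$.
\item[ii)] Low eigenforms satisfy $[\psi]_a\lesssim1$ and $\nu\to0$. An orthonormal basis of them subconverges in $L^2$ to an orthogonal basis of $H^2(N)$, and its harmonic members converge to a basis of $W_+\cap W_-$.
\item[iii)] A low eigenform with $\nu>0$ satisfies $\nu\gtrsim1/|\log\tau|$ and $[d\psi]_{a+1}\lesssim\nu$.
\end{itemize}
\end{lem}

\begin{proof}
i) Represent $[\psi]$ by a closed form $\tilde\psi$ which equals a pull-back $\xi$ outside fixed compact subsets of the bubbles. We can arrange that $|\nabla^k\tilde\psi|\lesssim\|\psi\|_{L^2}\rho^{-2-k}$. Write $\psi=\tilde\psi+d\vartheta$ with $\delta\vartheta=0$. The Bochner formula gives $(\Delta+5)|\vartheta|\le|\delta\tilde\psi|$. By \eqref{green}, $|\vartheta|\lesssim\|\psi\|_{L^2}\rho^{-1}$, and interior estimates finish the proof.

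ii) Apply Lemmas \ref{cpt} and \ref{sinelem} ii) to $\psi/[\psi]_a$. This gives the first two claims, and shows that the limits are orthogonal harmonic forms on $N$. There are $b_2(N)$ of them, because the forms $k(t)\xi$, with $k$ a logarithmic cut-off, have arbitrarily small Rayleigh quotient. The last claim follows from $H^2(M)\cong W_+\cap W_-$.

iii) The limit $\xi$ of $\psi$ is non-zero and orthogonal to $W_+\cap W_-$. Say $\xi\notin W_+$, and put $L=|\log\tau^+|$. By Poincar\'e-Lefschetz duality there is a closed $3$-form $\chi$ on $U_+$, pulled back from $N$ outside a compact subset of the bubble, with $|\chi|\lesssim\rho^{-3}$ and $\int_N\xi\wedge\chi\ne0$. By Stokes' theorem,
\[
1\lesssim\Big|\int_{U_+}d\psi\wedge\chi\Big|\lesssim(\nu L)^{1/2},
\]
which is the lower bound for $\nu$.

For any $\xi'$, consider the flux $j(t)=\int_{\{t\}\times N}*d\psi\wedge\xi'$. It varies by $O(\nu)$, because $\delta d\psi=\nu\psi$. The Cauchy-Schwarz inequality gives $\int_{2\tau^+}^1j^2\,dt/t\lesssim\int|d\psi|^2=\nu$. Hence $|j|\lesssim(\nu/L)^{1/2}+\nu\lesssim\nu$.

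Suppose now that $[d\psi]_{a+1}/\nu\to\infty$. Normalize $d\psi$ in this norm and rescale as in Lemma \ref{cpt}. We obtain a non-zero, exact and coclosed $3$-form $\gamma$, bounded by a multiple of $\rho^{-a-1}$. It cannot live on $C$, as $a+1$ is generic, nor on a bubble, by Lemma \ref{bub} iii).

So $\gamma$ lives on $S$, which is conformal to the cylinder $\RR_y\times N$. There $\gamma$ is closed, coclosed and $O(e^{\epsilon|y|})$. By the choice of $\epsilon$, it equals $dy\wedge\xi''+\chi'$ with $\xi''$ and $\chi'$ harmonic on $N$. Exactness gives $\chi'=0$, and the bound on the fluxes gives $\xi''=0$. This is a contradiction.
\end{proof}

Set $w=P_2(f)=\frac12(3f^2-1)$. The next lemma shows that multiplication by $w$ almost carries low eigenforms to eigenforms with eigenvalue $\mu$.

\begin{lem}\label{ladder}
Let $\psi$ be a low eigenform and $\psi_f=\nabla f\lrcorner\psi$. Then $\delta(w\psi)=-3f\psi_f$ and
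\begin{gather}
(\delta d-\mu)(w\psi)=R(\psi)+\nu w\psi-6f\,\nabla f\lrcorner d\psi,\label{lad}\\
R(\psi)=V\psi+6f\,h\cdot\psi+6\,df\wedge\psi_f-3\,d(f\psi_f),\nonumber
\end{gather}
where $V=\lambda f^2-3|df|^2-\mu w$. Moreover,
\[
[V]_2\lesssim H^2,\qquad [\psi_f]_{a+1}+[R(\psi)]_{a+2}\lesssim H .
\]
\end{lem}

\begin{proof}
For coclosed $\psi$ and any function $w$, the identity $L_{\nabla w}=\nabla_{\nabla w}+\nabla^2w\,\cdot$ gives
\[
\delta d(w\psi)=(\Delta w)\psi+2\nabla^2w\cdot\psi+w\,\delta d\psi-2\nabla w\lrcorner d\psi-d(\nabla w\lrcorner\psi).
\]
Substituting $\nabla^2w=3fh-\frac\lambda2f^2g+3\,df\otimes df$ yields \eqref{lad}. Since $V=-3(P-1)+O(\lambda-6)$, the bound on $V$ follows from \eqref{P}.

Write $\nu=l(l+1)$, so that $l\to0$. On the Ricci-flat cone over $M$, both $\nabla\hat f$ and $\hat\psi=s^l\psi$ are harmonic. The curvature tensor contracted with $\nabla\hat f$ is a skew-symmetrization of $\nabla\hh$. So $\Theta=\nabla\hat f\lrcorner\hat\psi$ satisfies, at $s=1$,
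\[
|\nabla^*\nabla\Theta|\lesssim|\hh||\nabla\hat\psi|+|\nabla\hh||\hat\psi|\lesssim H\rho^{-a-3}.
\]
Now $|\Theta|=s^k|\psi_f|$ with $k=\alpha+l-3$, and $k(k+5)\to-6$. Kato's inequality therefore gives $(\Delta+5)|\psi_f|\lesssim H\rho^{-a-3}$. By \eqref{green}, $[\psi_f]_{a+1}\lesssim H$. Interior estimates for $\Theta$ give $[\nabla\psi_f]_{a+2}\lesssim H$, and the bound on $R(\psi)$ follows.
\end{proof}

\begin{pro}\label{linear}
For large $i$, every $2$-form $\zeta$ which is $L^2$-orthogonal to $w\psi$ for all harmonic $\psi$ satisfies
\[
[\zeta]_a\le\tau^{-3\epsilon}\big([(\delta d-\mu)\zeta]_{a+2}+[\delta\zeta]_{a+1}\big).
\]
\end{pro}

\begin{proof}
Otherwise there is a sequence with $[\zeta]_a=1$ and $[E]_{a+2}+[\delta\zeta]_{a+1}\le\tau^{3\epsilon}$, where $E=(\delta d-\mu)\zeta$. Since $\int\rho^{-2a-2}\lesssim\tau^{-2\epsilon}$, the energy $\int|d\zeta|^2=\int\ip{\mu\zeta+E}{\zeta}$ is bounded. By Lemmas \ref{cpt} and \ref{sinelem} and non-resonance, $\zeta\to P_2(\cos t)\xi_0$ with $\xi_0\ne0$.

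The form $\xi_0$ is orthogonal to $W_+\cap W_-$. By Lemma \ref{low} ii) there is a low eigenform $\psi$ with $\nu>0$ whose limit $\xi$ has $e=\ip{\xi}{\xi_0}_{L^2(N)}\ne0$. Pairing \eqref{lad} with $\zeta$ gives
\begin{equation}\label{wr}
\int\ip{E}{w\psi}-\int\ip{\zeta}{R(\psi)}=\nu\int\Big(w\ip\zeta\psi-6f\ip{\zeta}{\nabla f\lrcorner\gamma}\Big),\qquad\gamma=\frac{d\psi}\nu .
\end{equation}
By \eqref{crude}, the left-hand side is $\lesssim\tau^{-2\epsilon}(\tau^{3\epsilon}+H)\lesssim\tau^\epsilon$.

By Lemma \ref{low} iii), $\gamma$ subconverges on $S$ to a form with $\delta\gamma=\xi$, and $|\zeta||\gamma|\lesssim\rho^{-5-2\epsilon}$ is uniformly integrable. Testing $\delta\gamma=\xi$ against the forms $k(t)\xi_0$ shows that
\[
\sin t\,\ip{\partial_t\lrcorner\gamma}{\xi_0}_{L^2(N)}=e\cos t+e'
\]
for some constant $e'$. So the integral on the right of \eqref{wr} tends to
\[
\int_{-1}^1\big(eP_2(x)^2+6x(ex+e')P_2(x)\big)\,dx=\tfrac25e+\tfrac85e=2e\ne0 .
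\]
Hence $\nu\lesssim\tau^\epsilon$, which contradicts $\nu\gtrsim1/|\log\tau|$.
\end{proof}

\section{The cubic obstruction}\label{s5}

Let $Y$ be a bubble and $c\in H^2(Y,\RR)$. Represent $c$ by a closed form $\tilde\psi$ which equals a pull-back $\xi$ near infinity. As $\xi^3=0$, we can define
\[
I(Y,c)=\int_Y\tilde\psi^3 .
\]
By Stokes' theorem and $H^1(N)=0$, this does not depend on $\tilde\psi$. Nor does it depend on the asymptotically isometric chart: on distant annuli two such charts differ by a map close to an isometry of $C$, and isometries preserve harmonic forms.

Recall that $\xi$ is basic and primitive for any Sasakian structure with the given metric \cite{BG}. Adding to $\xi$ the differential of a basic $1$-form does not change $I$, because the boundary term is the integral of a basic $5$-form.

\begin{lem}\label{pos}
Assume $b_2(N)>0$. Suppose that $Y$ carries a function $u$ such that $\nabla^2u$ is $J$-invariant and $\nabla^2u-g=O(\rho^{-2})$, with derivatives. Then $I(Y,[\omega])>0$.
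\end{lem}

\begin{proof}
\emph{Step 1: $Y$ is a small resolution of $C$.} The field $\nabla u$ is real holomorphic and has no zeros near infinity. Let $\phi_y$ be its flow. Since $\partial_y(e^{-2y}\phi_y^*g)=2e^{-2y}\phi_y^*(\nabla^2u-g)$ decays exponentially, the metrics $e^{-2y}\phi_y^*g$ converge on the end. The limit is a K\"ahler cone metric for $J$ which is asymptotic to $g$.

So the end of $Y$ is biholomorphic to the end of the Calabi-Yau cone $C$, which is a normal affine variety. By Hartogs' theorem this map extends to the Remmert reduction $\pi:Y\to C$. It is small by Lemma \ref{bub} i). It is not an isomorphism, since $b_2(N)>0$. The singularity of $C$ is rational and $Y$ is K\"ahler, so $\pi$ is projective.

\emph{Step 2: an involution.} A Gorenstein threefold singularity with a small resolution is terminal, and hence is a hypersurface double point \cite{Re}. Choose coordinates which are homogeneous for the Reeb field. By the splitting lemma the equation is $z_0^2=q(z_1,z_2,z_3)$ or $z_0z_1=q(z_2,z_3)$.

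In the second case, vary the weights $w_0,w_1$ of $z_0,z_1$ with their sum fixed. The volume of the link is proportional to $1/(w_0w_1)$, and it is critical at the Sasaki-Einstein Reeb field \cite{MSY}. So $w_0=w_1$, and we are again in the first case.

The involution $\iota:z_0\mapsto-z_0$ commutes with the Reeb and Euler fields. It acts on $N=(C\setminus0)/\RR_+$ with quotient $S^5$, so it acts as $-1$ on $H^2(N,\RR)$. For any $\xi$, the Gysin sequence shows that $\iota^*\xi+\xi$ is a multiple of $d\eta$ plus the differential of a basic form. The multiple is zero, because $\iota^*\eta-\eta$ is basic and so the condition $\int\xi\wedge\eta\wedge d\eta=0$ is preserved by $\iota$.

\emph{Step 3: comparison with the flop.} Let $Y'$ be $Y$ with the map $\iota\circ\pi$ to $C$. Let $\Gamma$ be the normalized graph of $Y\dashrightarrow Y'$, and let $Z\to\Gamma$ be a resolution which is an isomorphism over $C\setminus0$. Denote by $A$ and $B$ the pull-backs to $Z$ of $[\omega]$ from $Y$ and from $Y'$.

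By Step 2 they have representatives, pulled back from $Y$ and $Y'$, which equal $\xi$ and $-\xi$ near infinity and whose cubes both integrate to $I=I(Y,[\omega])$. The sum of these representatives has compact support. Its class in $H^2_c(Z)\cong H_4(Z)$ is $-D$, where $D$ is a real combination of exceptional divisors. These divisors map to curves or points in $Y$ and in $Y'$, so $D\cdot A^2=D\cdot B^2=0$. Therefore
\[
2I=-D\cdot(A^2-AB+B^2)=\tfrac12\,D\cdot(A+B)^2 .
\]
The class $-D=A+B$ is non-negative on compact curves, so $D\ge0$ by the negativity lemma \cite[Lemma 3.39]{KM}. As $A+B$ comes from a K\"ahler class on $Y\times Y'$, we get $I\ge0$.

If $I=0$, then every component of $D$ is contracted in $\Gamma$. Moreover $D$ is numerically trivial over $\Gamma$, so the same lemma, applied to $\pm D$, gives $D=0$. This is impossible, since $A+B$ is positive on any curve that dominates a compact curve of $Y$.
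\end{proof}

\begin{thm}\label{B}
Let $N$ be a non-round, non-resonant Sasaki-Einstein $5$-manifold. Then no sequence of smooth compact nearly K\"ahler manifolds is a simple degeneration to its sine-cone. Consequently, every simple degeneration to it consists eventually of sine-cones.
\end{thm}

\begin{proof}
The second assertion follows from the first and Theorem \ref{A}. Suppose that the first fails.

\emph{Step 1: approximation of $\beta$.} By Lemma \ref{low}, $\int w^2|\psi|^2$ is uniformly comparable to $\int|\psi|^2$ on harmonic forms. So we can write $\beta=w\psi+\zeta$, with $\psi$ harmonic, $[\psi]_2\lesssim m$, and $\zeta$ as in Proposition \ref{linear}. Then $(\delta d-\mu)\zeta=-R(\psi)$ and $\delta\zeta=3f\psi_f$. Lemma \ref{ladder}, Proposition \ref{linear} and \eqref{int} give
\begin{equation}\label{rem}
[\zeta]_a+[d\zeta]_{a+1}\lesssim\tau^{-3\epsilon}Hm .
\end{equation}
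By \eqref{crude} this is $o(\tau^\epsilon m)$. Hence $\psi/m$ subconverges to some $\xi\ne0$ in $W_+\cap W_-$. In particular $b_2(N)>0$. Let $c_\pm\in H^2(Y_\pm)$ be the classes which restrict to $\xi$.

Let $\Sigma$ be a fixed $2$-cycle in $Y_\pm$. Since $w\to1$ on the bubbles,
\begin{equation}\label{per}
\int_\Sigma\beta=m\,\big(c_\pm\cdot\Sigma+o(1)\big).
\end{equation}
The exact term of \eqref{defbeta} does not contribute, so $|\int_\Sigma\beta|\lesssim(\tau^\pm)^2$. Choosing $c_\pm\cdot\Sigma\neq0$, we get $m\lesssim\tau^2$.

Next, Lemma \ref{beta} and \eqref{rem} give $H\lesssim m+\tau^{-1-4\epsilon}mH$, and the last term can be absorbed. Thus
\begin{equation}\label{sharp}
H\lesssim m\lesssim\tau^2,\qquad [\zeta]_a+[d\zeta]_{a+1}\lesssim\tau^{-3\epsilon}m^2 .
\end{equation}

\emph{Step 2: the bubbles.} Let $k_\pm=\lim m/(\tau^\pm)^2<\infty$. On $Y_\pm$ we have $f\to\pm1$, and so $|df|\to0$ by \eqref{P}. By \eqref{sharp}, $h$ is bounded there and $|d\beta|\le|dw\wedge\psi|+|d\zeta|\to0$.

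Fix a point $p$ of the bubble. The functions $\pm(f(p)-f)/(\tau^\pm)^2$ have bounded Hessians in the rescaled metric. Their gradients at $p$ are bounded, since otherwise they would produce a parallel field on $Y_\pm$. So they subconverge to a function $u$ with $|\nabla^2u-g|\lesssim k_\pm\rho^{-2}$, with derivatives.

Since $\sigma\to0$, Lemma \ref{beta} shows that $\nabla^2u$ is $J$-invariant. Also $k_\pm>0$, because a complete manifold with $\nabla^2u=g$ is Euclidean. Comparing \eqref{defbeta} with \eqref{per}, we find
\[
c_\pm=\pm\frac2{k_\pm}[\omega].
\]
Lemma \ref{pos} applies to both bubbles and gives
\begin{equation}\label{positive}
I(Y_+,c_+)-I(Y_-,c_-)>0 .
\end{equation}

\emph{Step 3: an integral identity.} Pair \eqref{lad}, for the harmonic form $\psi$, with $\beta$. As $\delta d\beta=\mu\beta$ and $\delta\beta=0$, we obtain
\[
6\int f\ip{h\cdot\psi}{\beta}=-\int V\ip\psi\beta-6\int\ip{\psi_f}{\nabla f\lrcorner\beta}.
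\]
Here $[V]_2+[\psi_f]_{a+1}\lesssim m^2$ and $\nabla f\lrcorner\beta=w\psi_f+\nabla f\lrcorner\zeta$. So the right-hand side is $O(\tau^{-3\epsilon}m^4)$.

Harmonic $2$-forms on a compact nearly K\"ahler $6$-manifold are primitive of type $(1,1)$ \cite{Ve,Fo}. Let $x_1,x_2,x_3$ be the eigenvalues of the $J$-invariant part of $h$, and $y_1,y_2,y_3$ the diagonal coefficients of $\psi$ in a unitary eigenbasis. Both triples have sum zero, so
\[
\ip{h\cdot\psi}{h\cdot F}\,\mathrm{vol}=4\sum x_j^2y_j\,\mathrm{vol}=\tfrac12(h\cdot F)^2\wedge\psi .
\]
Now use $\beta=h\cdot F+O(m^2)$, then $\beta=w\psi+\zeta$ and \eqref{sharp}. We conclude that
\begin{equation}\label{zero}
\int_Mfw^2\,(\psi/m)^3=O(\tau^{-5\epsilon}m)\longrightarrow0 .
\end{equation}

On $U_\pm$, the function $fw^2$ is a constant tending to $\pm1$ plus a term $O(\rho)$. The latter contributes nothing in the limit, since $\rho\,|\psi/m|^3\lesssim\rho^{-5}$ and $(\psi/m)^3\to\xi^3=0$ in the bulk. As $\psi/m\to\xi$ near the equator, Stokes' theorem gives $\int_{U_\pm}(\psi/m)^3\to I(Y_\pm,c_\pm)$. Here the orientation $F^3$ is the complex one on both bubbles. So the integral in \eqref{zero} tends to $I(Y_+,c_+)-I(Y_-,c_-)$, which contradicts \eqref{positive}.
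\end{proof}

\section{Examples}\label{s6}

We first check non-resonance for the standard families. Then we treat $S^2\times S^3$ with no assumption on the convergence.

\subsection{Regular and toric manifolds}

\begin{pro}\label{nonres}
A non-round Sasaki-Einstein $5$-manifold which is regular or toric is non-resonant. In particular, Theorem \ref{B} applies to all the manifolds $Y^{p,q}$ of \cite{GMSW}.
\end{pro}

\begin{proof}
Let $\theta\ne0$ be coclosed with $\Delta\theta=j^2\theta$, where $j\in\{1,2\}$. Then $\Theta=r^j\theta$ is harmonic on $C$. Its components in $\Lambda^2_1\cong\RR$ and $\Lambda^2_6\cong\Lambda^1$ are harmonic and homogeneous of degree $j-2\in\{-1,0\}$. The integrated Bochner formula shows, as in Lemma \ref{sinelem}, that they are parallel. They vanish, since $C$ has no parallel $1$-form and $\theta$ is $L^2$-orthogonal to $d\eta$.

So $\Theta$ is primitive of type $(1,1)$, and $\theta$ is horizontal and anti-self-dual on $\ker\eta$. Let $T$ be the Reeb field. The condition $\delta\theta=0$ becomes $d(\eta\wedge\theta)=0$. Hence $d\theta=\eta\wedge L_T\theta$ and $\Delta\theta=-L_T^2\theta$. After complexifying, we may assume that $\theta$ has charge $\pm j$ under $T$.

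If $N$ is regular, it is the circle bundle of a $k$-th root of the canonical bundle of a del Pezzo surface. As $N\ne S^5$, we have $k\le2$. The complex volume form has charge $3$, so all charges lie in $\frac32\mathbb Z$. This excludes $j=1,2$.

Let $N$ be toric. Conjugating $\theta$ if necessary, we have $\bar\partial\Theta=0$, and $d\Theta=2j\,\partial\log r\wedge\Theta$ defines a class in $H^1(C\setminus0,\Omega^2)$. Via the volume form, this group is the space $T^1$ of first order deformations of $C$ \cite{Schl}. For an isolated toric Gorenstein singularity, $T^1$ is concentrated in the degree opposite to that of the volume form \cite{Al}. So $T$ acts trivially on $H^1(C\setminus0,\Omega^2)$, and $d\Theta$ is $\bar\partial$-exact.

Contracting with the holomorphic Euler field gives $\Theta=\bar\partial\vartheta$ for a $(1,0)$-form $\vartheta$. By type,
\[
\int_N\theta\wedge\bar\theta\wedge\eta=\int_Nd\vartheta\wedge\bar\theta\wedge\eta=0 .
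\]
As $\theta$ is anti-self-dual, $\theta=0$, a contradiction.
\end{proof}

\subsection{The sine-cone over $S^2\times S^3$}

The cone over the homogeneous Sasaki-Einstein $S^2\times S^3$ is the \emph{conifold} $\{\sum z_j^2=0\}\subset\CC^4$. Its volume density is $\frac{16}{27}$, so the sine-cone has volume $\frac{16}{27}\Vol(S^6)$.

The vertex of a three-dimensional Calabi-Yau cone with smooth link has normalized volume equal to $27$ times the density \cite{LX}. A singular klt threefold point has normalized volume at most $16$, with equality only for the ordinary double point \cite[Theorem 1.3]{LiuXu}. With the uniqueness of the cone metric, this gives:

\smallskip
$(*)$ \emph{A Calabi-Yau cone of complex dimension three, with smooth link and density at least $\frac{16}{27}$, is $\CC^3$ or the conifold.}
\smallskip

Compactness above the volume $\frac{16}{27}\Vol(S^6)$ follows easily from $(*)$. The next theorem crosses this threshold.

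\begin{thm}\label{C}
There is $\varepsilon_0>0$ such that the smooth compact nearly K\"ahler $6$-manifolds with
\[
\Vol(M)\ge\big(\tfrac{16}{27}-\varepsilon_0\big)\Vol(S^6)
\]
have uniformly bounded curvature. They form a compact set in the smooth topology, modulo diffeomorphisms, and have finitely many diffeomorphism types. In particular, the sine-cone over the homogeneous $S^2\times S^3$ is not a Gromov-Hausdorff limit of smooth compact nearly K\"ahler manifolds.
\end{thm}

\begin{proof}
Suppose that $\liminf\Vol(M_i)/\Vol(S^6)\ge\frac{16}{27}$ and that the curvature is unbounded. Let $|\mathrm{Rm}|$ attain its maximum $(\tau^+)^{-2}$ at $p$. Rescaling at $p$ gives a smooth, complete, non-flat Calabi-Yau manifold $Y_+$. Its asymptotic volume ratio is at least $\frac{16}{27}$, by the Bishop-Gromov inequality.

If a tangent cone at infinity of $Y_+$ were singular away from its vertex, an iterated tangent cone would be $\CC\times\CC^2/G$ with $G\ne1$ \cite{CCT}. Its density would be at most $\frac12$, which is impossible. So the link is smooth. By $(*)$ the cone is the conifold, and the volume ratio equals $\frac{16}{27}$.

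By monotonicity, the ratio of $\Vol B(p,r)$ to the volume of an $r$-ball in $S^6$ now tends to $\frac{16}{27}$ whenever $\tau^+\ll r\le\pi$. By \cite{CC1}, $M_i$ subconverges to a spherical suspension with pole $\lim p$, and every limit at scales $\tau^+\ll r\ll1$ is a metric cone of density $\frac{16}{27}$.

These cones form a connected set which contains the conifold. One that is close to the conifold has smooth link, by $\varepsilon$-regularity for Einstein metrics \cite{CC2}. It is Calabi-Yau, so it is the conifold by $(*)$. Hence all these cones are the conifold, and the suspension is the sine-cone over $S^2\times S^3$.

The convergence is smooth away from the vertices \cite{CC2}, and the curvature must also blow up near the second pole. The same argument, at a maximum of the curvature on that half, gives $\tau^-$ and $Y_-$. On both necks the almost isometric charts of consecutive annuli differ by isometries of the conifold, up to maps close to the identity. So they can be patched to embeddings $\Phi_i$ as in Definition \ref{def}.

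Thus $M_i$ is a simple degeneration, contrary to Theorem \ref{B} and Proposition \ref{nonres}. This proves the curvature bound. The diameters are at most $\pi$, so compactness and finiteness follow from the Cheeger-Gromov theorem. The last assertion follows from the continuity of volume \cite{CC2}.
\end{proof}

The following problem remains open.

\smallskip
\noindent{\bf Question.} Is it true, for every non-round Sasaki-Einstein $5$-manifold, that its sine-cone is not a Gromov-Hausdorff limit of smooth nearly K\"ahler manifolds?
\smallskip

By Theorem \ref{B}, a counterexample would need a resonant link or a degeneration which is not simple, such as one with a tree of singular bubbles.

\end{document}
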